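\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\F}{2^{O(\sqrt{\log n\log\log n})}}

\begin{document}

\title[Motorcycle Graphs in Almost Linear Time]{Motorcycle Graphs and Straight Skeletons\\ in Almost Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the motorcycle graph of $n$ motorcycles can be computed in expected time $n\cdot\F=n^{1+o(1)}$ on the real-RAM. The algorithm needs no general position and no bound on the precision of the input, and it allows new motorcycles to be launched at crash points. As a consequence, the straight skeleton of any polygon with $n$ vertices, with or without holes, can be computed within the same bound. The previous exponents were $4/3$ for motorcycle graphs and non-degenerate polygons, and $17/11$ for arbitrary polygons.

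\medskip\noindent\textbf{Keywords:} Planar computational geometry, motorcycle graph, straight skeleton, separation certificate, logarithmic method
\end{abstract}

\maketitle

\section{Introduction}

Place $n$ motorcycles in the plane and let each drive along a straight line at its own constant speed, leaving a track. A motorcycle that reaches the track of another one crashes and stops. The final tracks form the \emph{motorcycle graph}. This graph has linear size. It is hard to construct because the supporting lines have up to $\binom n2$ crossings, and whether a crossing is reached depends on earlier crashes.

Eppstein and Erickson~\cite{EE} introduced the problem to isolate the main difficulty in computing the \emph{straight skeleton} of a polygon~\cite{AAAG}. This is the graph traced by the vertices while all edges move inward at unit speed, and it is the standard tool for constructing mitered offsets and roofs. It has been open since then whether the two structures can be computed in close to linear time.

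Our main result determines the exponent of the running time to be~$1$.

\begin{theorem}\label{thm:main}
The motorcycle graph of $n$ motorcycles and walls can be computed by a Las Vegas algorithm in expected time $n\cdot\F$. This also holds if new motorcycles are launched at crash points, where $n$ counts these as well.
\end{theorem}

A known reduction carries the bound over to straight skeletons.

\begin{theorem}\label{thm:skeleton}
The straight skeleton of a polygon with $n$ vertices, possibly degenerate and possibly with holes, can be computed in expected time $n\cdot\F$.
\end{theorem}

\subsection{Previous Work}

Eppstein and Erickson~\cite{EE} computed both structures in $O(n^{17/11+\varepsilon})$ time, by maintaining the next event with range searching. Cheng and Vigneron~\cite{CV} computed motorcycle graphs in $O(n^{3/2}\log n)$ time, by following the motorcycles through a cutting of the supporting lines. Vigneron and Yan~\cite{VY} achieved $O(n^{4/3+\varepsilon})$ by extending and shortening tentative tracks. They also gave near-linear bounds for special cases, such as few directions, or motorcycles induced by a simple polygon with $O(\log n)$-bit coordinates.

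Cheng and Vigneron also reduced straight skeletons of non-degenerate polygons to motorcycle graphs. Huber and Held~\cite{HH} extended this connection to degenerate input, where a simultaneous crash can launch a new motorcycle. Cheng, Mencel and Vigneron~\cite{CMV} gave a reduction that takes $O(n\log^2n)$ time for any number of holes. The algorithms of~\cite{CV,VY} need all supporting lines in advance. The resulting bounds for straight skeletons are therefore $O(n^{4/3+\varepsilon})$ for non-degenerate polygons and $O(n^{17/11+\varepsilon})$ in general. We know of no smaller exponents for the unrestricted problems.

\subsection{Relation to Previous Work}

Our data structure resembles the dynamic convex hull structure of Brodal and Jacob~\cite{BJ}. To be sure that no intersection of two changing hulls is missed, they keep a \emph{separation certificate}, and they bound the cost of repairing it by a geometric monotonicity. They combine this with the logarithmic method~\cite{BS} and with secondary structures obtained by bootstrapping. An element stays in an outdated place until it is forced to move, and forced moves are charged to deletions level by level.

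We use similar ingredients for growing segments. The monotonicity is that tracks only grow, so all repairs of a certificate can be analyzed in a single picture, the latest one. The role of a deletion is played by a crash. Convex hulls are replaced by bundles of similar motorcycles, which come from Matou\v{s}ek's simplicial partitions~\cite{Mat}.

The latest picture shows that the bundles can be divided into small groups with little interaction. The algorithm does not know these groups, since they depend on future crashes. It learns them with multiplicative weights and randomized rounding, following the online algorithms of Alon, Awerbuch, Azar, Buchbinder and Naor~\cite{AAABN}. Expensive bundles are dissolved and reinserted into the logarithmic method, an idea from Chan's structure for three-dimensional hulls~\cite{Chan}. Our counting arguments use the sampling technique of Clarkson and Shor~\cite{CS}. The fact that tracks are permanent and do not cross was exploited earlier by Ishaque, Speckmann and T\'oth~\cite{IST}, for rays that are shot one at a time.

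\subsection{Structure of the Article}

Section~\ref{sec:spec} specifies the problem and derives Theorem~\ref{thm:skeleton}. Section~\ref{sec:overall} reduces Theorem~\ref{thm:main} to one component, the guard. Section~\ref{sec:cert} describes the certificate kept by a guard, Section~\ref{sec:mono} its monotonicity, Section~\ref{sec:weights} a helper data structure, and Section~\ref{sec:contact} the repair algorithm. Section~\ref{sec:releases} contains the geometric analysis, and Section~\ref{sec:open} lists open problems.

\section{Problem Specification}\label{sec:spec}

\subsection{Motorcycle Graphs: Problem Definition}

A motorcycle has a launch time, a start point and a nonzero velocity. Its current position is its \emph{tip}, and its \emph{track} is the closed segment from its start point to its tip. A \emph{wall} is a segment of positive length, which we regard as the track of a motorcycle that has already stopped at time~$0$. Motorcycles and walls are called \emph{objects}.

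A motorcycle stops at the first time after its launch at which its tip lies on the track of another object. The input motorcycles are launched at time~$0$. After the crashes at a time~$t$ and a point~$z$, a deterministic \emph{launch rule} may inspect the tracks through~$z$ and launch one new motorcycle from~$z$ at time~$t$. The time used by this rule is not counted. We are given an upper bound~$n$ on the total number of objects.

As usual, the input motorcycles have distinct start points, walls have disjoint relative interiors, and no motorcycle is launched along an existing track. We use the following consequences of the definition.
\begin{enumerate}
\item[(P1)] A common point of two tracks is an endpoint of at least one of them. In particular, two tracks share at most one point.
\item[(P2)] A moving object whose tip lies on another track after its launch time stops at that time.
\item[(P3)] Motorcycles launched at the same time have distinct start points, and a stopped object has a track of positive length.
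\end{enumerate}

\subsection{Computational Model}

We use the real-RAM with uniform random numbers. Logarithms are binary, and $n$ is larger than a suitable constant.

The clock of our simulation shows a \emph{moment}, which is either a time~$t$ or a symbol~$t^+$. A statement holds at~$t^+$ if it holds throughout some interval $(t,t+\eta)$. All stops and launches of time~$t$ precede the moment~$t^+$. Every event is the first moment at which some semialgebraic condition of constant size holds. By quantifier elimination~\cite{BPR}, two such moments, or the positions of tips at two such times, can be compared with $O(1)$ arithmetic operations.

\subsection{Application to Straight Skeletons}

The motorcycle graph \emph{induced} by a polygon has the edges as walls. It has one motorcycle at each reflex vertex, with the velocity that this vertex has when the polygon starts to shrink. (Computing these velocities takes square roots.) The launch rule is that of~\cite{HH}. If two or more motorcycles crash simultaneously at a point, and the tracks there leave an angle larger than~$\pi$, then one new motorcycle is launched. It is determined in constant time from the two motorcycles bounding this angle.

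\begin{theorem}[\cite{CMV}]\label{thm:cmv}
Given a polygon with $n$ vertices, possibly degenerate and possibly with holes, and given its induced motorcycle graph, the straight skeleton can be computed in $O(n\log^2n)$ time.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:skeleton}]
A launch replaces at least two moving motorcycles by one, so there are at most $3n$ objects. Keeping the tracks at each crash point in angular order implements the launch rule in $O(n\log n)$ total time. Now apply Theorems~\ref{thm:main} and~\ref{thm:cmv}.
\end{proof}

\section{Overall Data Structure}\label{sec:overall}

Throughout, we use the parameters
\[
\rho=2^{\lceil\sqrt{\log n\log\log n}\,\rceil}\qquad\text{and}\qquad r=\rho^{10}.
\]
They keep these values in all recursive instances. Note that $\rho$ exceeds every fixed power of $\log n$.

\subsection{Detector Data Structure}

A \emph{detector} stores some of the objects, schedules its own events, and \emph{reports} pairs of objects. It has two operations.
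\begin{description}
\item[\textsc{Insert}$(a)$] Adds an object that is already moving or has stopped.
\item[\textsc{Stop}$(a)$] Announces that the stored object~$a$ stops now.
\end{description}
Two stored objects are \emph{joined at}~$z$ if they are connected by a chain of reported pairs in which every track contains~$z$. A structure is \emph{settled} at time~$t$ if the clock shows~$t$ and it has no pending work for this time.

\begin{theorem}\label{thm:detector}
There is a detector such that, whenever it is settled, any two stored objects whose tracks contain a common point~$z$ are joined at~$z$. Its expected total running time, including the reporting of pairs, is $n\cdot\F$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We insert all objects into one detector. For each reported pair we schedule the first time, from now on, at which the two tracks meet under the present velocities. We recompute this time when one of the two objects stops.

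At a time~$t$ we first let the detector settle. For every reported pair that is now due, with common point~$z$, we record both tracks in a dictionary under~$z$. If one of the two objects is moving, was launched before~$t$ and has its tip at~$z$, we mark it. Then we stop the marked objects, apply the launch rule, and insert the new motorcycles, all in a fixed order.

Suppose that the simulation is correct before time~$t$. If $z$ lies on at least two tracks at time~$t$, then each of them is in a reported pair with another track through~$z$. So exactly the crashing motorcycles are marked, and the launch rule sees all tracks through~$z$. Each reported pair costs $O(\log n)$ additional time.
\end{proof}

\subsection{Guard Data Structure}

A \emph{guard} has a size parameter~$s$, a power of two with $r^2\le s\le n^2$. It is created with at most~$s$ objects, its \emph{members}. These are also its first \emph{visitors}. Further visitors can be added, up to $2s$ in total, and the guard is told when a visitor stops.

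A guard can report pairs, and it can insert visitors into its own \emph{secondary detectors}. It can also \emph{release} a member, once per member, and is then no longer responsible for it. The following theorem is proved in Sections~\ref{sec:cert}--\ref{sec:releases}.

\begin{theorem}\label{thm:guard}
There is a guard with the following properties.
\begin{enumerate}
\item[(G1)] Suppose that the guard is settled, and that $z$ lies on the tracks of an unreleased member~$a$ and of a visitor~$b$. Then $z$ lies on the track of a visitor~$b'$ such that
\begin{itemize}
\item $b'=b$, or $\{b,b'\}$ has been reported; and
\item $b'=a$, or $\{a,b'\}$ has been reported, or some secondary detector stores both $a$ and~$b'$.
\end{itemize}
\item[(G2)] At all times the number of released members is at most $d+O(s/\log^2n)$, where $d$ is the number of members stopped since the creation of the guard.
\item[(G3)] Each secondary detector receives at most $5s/\rho$ objects, and together they receive at most $s\rho^{O(1)}$.
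\item[(G4)] The releases do not depend on the random choices of the guard. For a fixed input, the secondary detectors receive $O(s\log^8n)$ objects in expectation, and the expected time spent outside them is $s\rho^{O(1)}$.
\end{enumerate}
\end{theorem}

\subsection{Logarithmic Method}

A detector keeps a sequence of objects, in which repetitions are allowed. \textsc{Insert}$(a)$ appends~$a$. The sequence is divided into consecutive \emph{blocks} according to the binary expansion of its length, with the longest block first. A block of length $s=2^j$ has \emph{rank}~$j$, and it exists while fewer than~$s$ entries follow it.

The members of a block are the objects occurring in it. Its visitors are the objects occurring in it or after it. If $s<r^2$, we report all pairs of a member and a visitor, in $O(sr^2)$ time. Otherwise the block has a guard, which is discarded with its secondary detectors when the block ceases to exist. Pairs reported by guards and secondary detectors count as reported by the detector.

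When a guard releases a member, we append this object to the sequence again, at the same moment. This is a \emph{forced move}. A \textsc{Stop} is passed to all guards of which the object is a visitor. It does not itself move anything.

\begin{lemma}\label{lem:length}
If a detector receives $m\le n$ objects, its sequence has at most $10m\log n$ entries. The lengths of all blocks ever created sum to $O(m\log^2n)$.
\end{lemma}
\begin{proof}
Suppose that the length reaches $I=\lceil10m\log n\rceil\le n^2$. Up to then, at most $3\log n$ ranks are used, and at most $I/2^j$ blocks of rank~$j$ are created. Only one block of each rank exists at a time, so a \textsc{Stop} contributes to the term~$d$ of (G2) at most once per rank. Hence
\[
I\le m+3\log n\,\bigl(m+O(I/\log^2n)\bigr)\le 4m\log n+I/2<I,
\]
a contradiction. The second claim follows by summing over the ranks.
\end{proof}

\subsection{Bootstrapping}

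The secondary detectors are built in the same way. Simultaneous work is done in a fixed order: a detector finishes its own work before its secondary detectors start theirs, and other ties are broken by indices.

\begin{proof}[Proof of Theorem~\ref{thm:detector}]
By Lemma~\ref{lem:length} and (G3), a detector with $m$ objects has secondary detectors with at most $50m\log n/\rho\le m/\sqrt\rho$ objects each. The recursion depth is therefore at most $L=2\log n/\log\rho$.

We prove correctness by induction from the deepest level upward. Let $z$ lie on the tracks of $a$ and~$b$, where the last occurrence of~$a$ precedes that of~$b$. Consider the block containing the last occurrence of~$a$. It has $a$ as a member and $b$ as a visitor. If it has no guard, the pair has been reported. Otherwise the guard has not released~$a$, since $a$ would then occur later. By (G1) and induction, $a$ and~$b$ are joined at~$z$.

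The stops and launches are those of the true motorcycle graph, and releases are deterministic. So the input of a guard depends only on random choices made at smaller depths, and (G4) applies. Let $W_i$ be the total number of objects received by detectors at depth~$i$. Then $W_0\le n$, and Lemma~\ref{lem:length} gives
\[
\mathrm{E}[W_{i+1}]=O(\log^{10}n)\cdot\mathrm{E}[W_i].
\]
The expected time at depth~$i$ is $\rho^{O(1)}\mathrm{E}[W_i]$. This includes the common event queue: by (G3) it holds $n\rho^{O(L)}=n^{O(1)}$ events, so an operation on it takes $O(\log n)$ time. The total is
\[
n\cdot\rho^{O(1)}(\log n)^{O(L)}=n\cdot\F.\qedhere
\]
\end{proof}

\section{Geometry of Guarding: Separation Certificate}\label{sec:cert}

A guard divides its members into bundles and encloses the tracks of each bundle in a tube. The certificate states, for every visitor and every bundle still in use, that the visitor stays outside the tube or that the pair has been dealt with.

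\subsection{Bundles}

Let $t_0$ be the latest launch time of a member, where walls count as launched at time~$0$. When the guard is created, we represent each member by a point $x=(g,p,v,\ell)\in\R^9$. Here $g$ is the start point, and $\ell$ consists of the three coefficients of an affine function whose zero set is the supporting line. For a moving member, $p$ is its tip at time~$t_0$ and $v$ its velocity. For a stopped member, $p$ is its final tip and $v=0$. This representation is \emph{not} updated when the member stops later.

For any $x\in\R^9$ we write $g_x,p_x,v_x,\ell_x$ for its parts, and put
\[
e_x(t)=p_x+(t-t_0)v_x,\qquad q_x=(g_x+p_x)/2 .
\]
If $x$ represents a member, then $q_x$ lies on its track and is called its \emph{anchor}.

\begin{lemma}\label{lem:anchor}
A point is the anchor of at most two members.
\end{lemma}
\begin{proof}
If $g\ne p$, the anchor is in the relative interior of the track. By (P1) this holds for at most one member. If $g=p$, the member was launched at this point at time~$t_0$. By (P3) this holds for at most one member.
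\end{proof}

By the same argument, different members have different representatives in~$\R^9$. A hyperplane \emph{crosses} a set if it meets the set without containing it.

\begin{theorem}[\cite{Mat}]
Let $P$ be a set of $m$ points in $\R^d$, with $d$ fixed, and let $\sqrt m\le\kappa<m$. In $O(m\log m)$ time one can partition $P$ into classes of size between $\kappa$ and $2\kappa$, and enclose each class in a relatively open simplex, such that every hyperplane crosses $O((m/\kappa)^{1-1/d})$ of the simplices.
\end{theorem}

We apply this with $\kappa=s/r\ge\sqrt s$, and use a single class if there are at most~$\kappa$ members. The classes are the \emph{bundles}. There are at most~$r$ of them, with at most $2s/r$ members each.

For a bundle~$\alpha$, push every facet of its simplex inward until it touches a point of the class, and intersect the result with the bounding box of the class. This gives a compact convex polytope~$\sigma_\alpha$ of constant complexity that contains the class. Every affine function on $\R^9$ has constant sign ($+$, $-$ or~$0$) on all but $O(r^{8/9})$ of these polytopes.

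\subsection{Tubes}

For a bundle~$\alpha$ and a time $t\ge t_0$, define
\begin{align*}
K_\alpha(t)&=\operatorname{conv}\{g_x,\;p_x,\;e_x(t)\;:\;x\in\sigma_\alpha\},\\
D_\alpha&=\{z\in\R^2\;:\;\ell_x(z)=0\text{ for some }x\in\sigma_\alpha\}.
\end{align*}
The \emph{tube} of $\alpha$ is $U_\alpha(t)=K_\alpha(t)\cap D_\alpha$. It is described by a formula of constant size. It contains the track of each member of~$\alpha$ at time~$t$, whether or not that member has stopped in the meantime.

\subsection{Dealing with Degeneracy}

Many tracks can end in one point, and we cannot afford to report all their pairs. The guard therefore keeps a dictionary that assigns \emph{owners} to points. When a visitor~$b$ \emph{presents} a point~$z$ of its track, it becomes the owner if $z$ has none. If $z$ is owned by another visitor~$b'$, we report $\{b,b'\}$ and \emph{drop} $z$ from~$b$. The \emph{reduced track} of~$b$ is its track without the dropped points.

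A visitor presents its start point when it is added. It presents its final tip when it stops, or when it is added if it has stopped already. A moving tip is presented as described below. By (P2), only the start point and the final tip can be dropped.

\subsection{Contacts}

For each bundle~$\alpha$ and visitor~$b$, we schedule the first moment at which the reduced track of~$b$ meets the tube of~$\alpha$, assuming that $b$ keeps its present velocity. We reschedule when $b$ stops or drops a point.

If this event is due at a time~$t$, as opposed to a moment~$t^+$, and $b$ is moving, then $b$ first presents its tip. If the event is still due afterwards, it is a \emph{contact} $(\alpha,b)$. An event due at a moment~$t^+$ is always a contact. Contacts are handled in Section~\ref{sec:contact}. After its contact, a pair is never scheduled again.

\section{Geometric Monotonicity}\label{sec:mono}

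Fix any step in the life of a guard. If the clock shows~$t$, put $T=t$. If it shows~$t^+$, choose $T>t$ such that no stop or launch occurs in $(t,T]$. We call $T$ the \emph{reference time}. The next lemma says that all past contacts are visible at this one time.

\begin{lemma}\label{lem:witness}
Every contact $(\alpha,b)$ so far has a \emph{witness} $z\in U_\alpha(T)$ on the track of~$b$ at time~$T$, such that $z$ is owned by~$b$ or lies in the relative interior of this track. A point is such a witness for at most two visitors.
\end{lemma}
\begin{proof}
Tracks only grow. So do tubes, because $e_x(t)$ lies between $p_x$ and $e_x(T)$ for $t_0\le t\le T$.

For a contact at a time~$t$, take a common point of the tube and the reduced track at that time. If it is an endpoint, it has been presented and not dropped, so $b$ owns it. For a contact at~$t^+$, take a common point at a time $t'<T$ slightly larger than~$t$. If it is a fixed endpoint, then again $b$ owns it. If it is the moving tip, then $b$ moves on after~$t'$, and the point is interior at time~$T$.

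A point has one owner, and by (P1) it is interior to at most one track.
\end{proof}

\section{Helper Data Structure: Weighted Groups}\label{sec:weights}

Choose one member of each bundle, and call its anchor the anchor of the bundle. A \emph{group} is a set of at most $2r/\rho$ bundles of the form
\[
\{\alpha:\text{the anchor of $\alpha$ lies in }\Delta\},
\]
where $\Delta$ is an intersection of at most four closed halfplanes. Halfplanes cut $O(r^2)$ subsets out of $r$ points. Hence the family~$\HH$ of all groups has size $O(r^8)$ and can be listed in $r^{O(1)}$ time. Put $u=s/\rho$. The bundles of a group have at most $4u$ members in total.

We keep a weight $X_h$ for each group~$h$, and a weight $Y_{hb}$ for each group~$h$ and visitor~$b$. Informally, $X_h$ is the extent to which we use~$h$, and $Y_{hb}$ is the extent to which we test $b$ against~$h$. All weights start at $1/|\HH|$. Define
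\[
w(\alpha,b)=\sum_{h\ni\alpha}Y_{hb},\qquad
\Phi=u\sum_hX_h+\sum_{h,b}Y_{hb}.
\]
There is one operation, which is only called when $w(\alpha,b)<1$.
\begin{description}
\item[\textsc{Raise}$(\alpha,b)$] For every group $h\ni\alpha$: if $2Y_{hb}\le X_h$, double $Y_{hb}$; otherwise multiply $X_h$ by $1+1/u$.
\end{description}

\begin{lemma}\label{lem:weights}
Weights never decrease, and $Y_{hb}\le X_h$ always holds. Moreover:
\begin{enumerate}
\item[(a)] After $N$ raises, $\Phi\le u+2s+2N$.
\item[(b)] Let $\HH^*\subseteq\HH$, and let $\Pi$ be a set of pairs $(h,b)$ with $h\in\HH^*$. The number of calls \textup{\textsc{Raise}}$(\alpha,b)$ such that $\alpha\in h$ for some $(h,b)\in\Pi$ is $O((u|\HH^*|+|\Pi|)\log n)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first sentence is immediate. The initial weights contribute at most $u+2s$ to~$\Phi$. In a raise, the group~$h$ adds either $Y_{hb}$ or $X_h<2Y_{hb}$ to~$\Phi$. The total increase is at most $2w(\alpha,b)<2$, which proves~(a).

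A call counted in (b) has $Y_{hb}<1$. It either doubles $Y_{hb}$, or it multiplies $X_h<2$ by $1+1/u$. The first happens $O(\log n)$ times per pair of~$\Pi$. The second happens $O(u\log n)$ times per group of~$\HH^*$, since $(1+1/u)^u\ge2$.
\end{proof}

\section{Algorithm Contact}\label{sec:contact}

Put $\tau=(s/r)\lceil\log^7n\rceil$ and $\lambda=2\ln n$. When the guard is created, each group~$h$ draws an independent threshold $\theta_h$ uniformly from $[0,1/\lambda]$. A contact $(\alpha,b)$ is handled as follows.
\begin{enumerate}
\item While $w(\alpha,b)<1$ and fewer than $\tau$ raises have been charged to~$\alpha$ in total, call \textsc{Raise}$(\alpha,b)$ and charge it to~$\alpha$.
\item If still $w(\alpha,b)<1$, \emph{dissolve} $\alpha$: release its members, cancel its events, and return.
\item If some group $h\ni\alpha$ has $Y_{hb}\ge\theta_h$, \emph{register} $b$ with the first such group, unless it is registered there already. Otherwise report $\{a,b\}$ for all members $a\neq b$ of~$\alpha$.
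\end{enumerate}
To register $b$ with~$h$, we insert it into the newest secondary detector of~$h$. If there is none, or if the newest one has had $u$ registrations, we first create a new one and insert all members of all bundles of~$h$. The older detectors of~$h$ keep running. An object is never inserted twice into the same detector.

\begin{lemma}
The guard satisfies \textup{(G1)}, \textup{(G3)} and \textup{(G4)}.
\end{lemma}
\begin{proof}
For (G1), let $b'=b$ if $b$ has not dropped~$z$, and let $b'$ be the owner of~$z$ otherwise. In the second case $\{b,b'\}$ has been reported. The point~$z$ lies on the reduced track of~$b'$ and in the tube of the bundle~$\alpha$ of~$a$. As $\alpha$ is not dissolved, the contact $(\alpha,b')$ has reached Step~3, which gives the claim.

A secondary detector receives at most $4u+u=5s/\rho$ objects. If $n_h$ visitors register with~$h$, the detectors of~$h$ receive at most
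\[
4u\lceil n_h/u\rceil+n_h\le4u+5n_h
\]
objects, and none if $n_h=0$. Since $n_h\le2s$, this proves (G3).

The thresholds are only read in Step~3, so contacts, weights and releases do not depend on them. Consider the final weights. A visitor~$b$ registers with~$h$ with probability at most $\lambda Y_{hb}$, and $n_h>0$ with probability at most $\lambda X_h$. The expected number of objects in secondary detectors is thus at most $5\lambda\Phi$. There are at most $r\tau$ raises, so this is $O(s\log^8n)$ by Lemma~\ref{lem:weights}(a).

Step~3 finds no group with probability at most $e^{-\lambda w(\alpha,b)}\le n^{-2}$. So it reports at most $2s\cdot s/n^2\le2s$ pairs in expectation. The remaining work consists of the construction, $O(sr)$ events and $r\tau$ raises, and takes $s\rho^{O(1)}$ time.
\end{proof}

\section{Analysis of Forced Moves}\label{sec:releases}

It remains to prove (G2). Fix a step in the life of the guard, with reference time~$T$. In this section all tracks are taken at time~$T$. None of the constructions below is carried out by the algorithm.

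A bundle is \emph{stale} if all its members have stopped since the guard was created. In every other bundle, choose a member for which this is not the case, its \emph{leader}. If $x$ represents a leader, then its track is exactly the segment from $g_x$ to $e_x(T)$, and this segment contains~$p_x$.

Let $B$ be the set of tracks of all visitors. Let $R\subseteq B$ consist of the tracks of the leaders and of the members that supply the anchors of the bundles. Then $|B|\le2s$ and $|R|\le2r$.

\subsection{A Decomposition of the Plane}

\begin{lemma}\label{lem:cut}
There are a set $\TT$ of $O(\rho\log n)$ closed trapezoids with disjoint nonempty interiors that cover all tracks of~$B$, and a set $Z$ of $O(\rho\log n)$ points that includes their corners, with the following property. For each $\Delta\in\TT$, the set $\Delta\setminus Z$ meets at most $s/\rho$ tracks of~$B$ and at most $r/\rho$ tracks of~$R$.
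\end{lemma}
\begin{proof}
Triangles count as trapezoids. Choose coordinates in which distinct endpoints of tracks have distinct abscissae. For a large constant~$c$, sample each track of~$R$ with probability $c\rho\log n/r$, and each other track with the smaller probability $c\rho\log n/s$, all independently.

Call a trapezoid with at most six points removed a \emph{range}. Ranges have constant description complexity, so only $n^{O(1)}$ subsets of~$B$ arise as the set of tracks meeting a range~\cite{BPR}. If such a subset has more than $s/\rho$ tracks, or more than $r/\rho$ tracks of~$R$, then it contains at least $c\log n$ sampled tracks in expectation. By Chernoff's and Markov's inequalities, there is a sample of size $O(\rho\log n)$ with at least three tracks from each of these subsets.

Let $\TT$ be the vertical decomposition of this sample inside a large box. That is, from every sampled endpoint we draw vertical segments up and down to the next sampled track or the box. Let $Z$ consist of all corners and all sampled endpoints. By (P1), both sets have size $O(\rho\log n)$.

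Let $\Delta\in\TT$. A sampled endpoint in~$\Delta$ lies on one of its two bounding vertical lines, so there are at most two such points. Remove them and the corners from~$\Delta$. A sampled track that meets the resulting range contains the top side or the bottom side of~$\Delta$. There are at most two such tracks, and the bounds follow.
\end{proof}

Put $k=|\TT|+|Z|=O(\rho\log n)$. We say that a track \emph{uses} $\Delta\in\TT$ if it meets $\Delta\setminus Z$.

\subsection{Good Bundles}

Consider the lines through the sides of the trapezoids, and the horizontal and vertical lines through the points of~$Z$. For each such line $f=0$, and for each $w\in Z$, we call the following affine functions of $x\in\R^9$ \emph{test functions}:
\[
f(g_x),\quad f(p_x),\quad f(e_x(T)),\quad f(q_x),\quad \ell_x(w).
\]
There are $O(k)$ of them. Put $\Lambda=\lceil\log^3n\rceil$. A bundle~$\alpha$ is \emph{good} if it is not stale and
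\begin{enumerate}
\item[(i)] every test function has constant sign on $\sigma_\alpha$;
\item[(ii)] neither the anchor of its leader nor the relative interior of its leader's track meets~$Z$;
\item[(iii)] its leader uses at most $\Lambda$ trapezoids.
\end{enumerate}

\begin{lemma}\label{lem:good}
All but $O(r/\log^2n)$ bundles are good or stale.
\end{lemma}
\begin{proof}
Condition (i) fails for $O(kr^{8/9})=O(r\rho^{-1/9}\log n)$ bundles. By Lemma~\ref{lem:anchor} and (P1), condition (ii) fails for at most $3k$ bundles. Each trapezoid is used by at most $r/\rho$ leaders, so (iii) fails for at most $kr/(\rho\Lambda)=O(r/\log^2n)$ bundles.
\end{proof}

The tube of a good bundle goes only where its leader goes.

\begin{lemma}\label{lem:confine}
If $\alpha$ is good and $U_\alpha(T)$ meets $\Delta\setminus Z$ for some $\Delta\in\TT$, then the leader of~$\alpha$ uses~$\Delta$.
\end{lemma}
\begin{proof}
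Let $a$ be the leader's track, and suppose that it does not use~$\Delta$. Then $a\cap\Delta$ is convex and contained in~$Z$, so it is empty or a single point. Write $\Delta$ as the intersection of the halfplanes $f\le0$ given by its sides. There are three cases.

\emph{The supporting line of $a$ misses~$\Delta$.} All corners of $\Delta$ are strictly on one side of this line. By~(i), for every $x\in\sigma_\alpha$ the function $\ell_x$ has the same nonzero sign at all corners. So $D_\alpha$ misses~$\Delta$.

\emph{The line meets $\Delta$, but $a$ does not.} By Helly's theorem on this line, $a$ misses one of the halfplanes $f\le0$. By~(i), $f$ is positive at $g_x$, $p_x$ and $e_x(T)$ for every $x\in\sigma_\alpha$. So $K_\alpha(T)$ misses~$\Delta$.

\emph{The intersection $a\cap\Delta$ is a point $w\in Z$.} By~(ii), $a$ has positive length and $w$ is one of its endpoints. Hence one of the sides has $f(w)=0$ and $f>0$ on $a\setminus\{w\}$. For the leader, each of the points $g_x,p_x,e_x(T)$ either equals~$w$ or has $f>0$. By~(i), applied to $f$ and to the horizontal and vertical lines through~$w$, the same holds for every $x\in\sigma_\alpha$. So $K_\alpha(T)\cap\Delta\subseteq\{w\}$.

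In each case the tube misses $\Delta\setminus Z$.
\end{proof}

\subsection{Linked Trapezoids}

Two trapezoids are \emph{linked} if they are equal or are both used by the leader of some good bundle.

\begin{lemma}\label{lem:links}
There are $O(\Lambda k)$ linked pairs.
\end{lemma}
\begin{proof}
For each linked pair of distinct trapezoids, fix the track of a leader that links them. Select each trapezoid independently with probability $1/\Lambda$. Keep a pair if both its trapezoids are selected and its track uses no other selected trapezoid. By~(iii), a pair is kept with probability at least $\Lambda^{-2}(1-1/\Lambda)^{\Lambda-2}\ge1/(e\Lambda^2)$.

We claim that the kept pairs form a planar graph. Put a vertex in the interior of each selected trapezoid. For a kept pair $\Delta,\Delta'$, choose points $z\in\Delta\setminus Z$ and $z'\in\Delta'\setminus Z$ on its track. Draw the edge from the vertex of $\Delta$ to~$z$, along the track to~$z'$, and on to the vertex of~$\Delta'$. By~(ii) the segment $zz'$ avoids~$Z$, so it misses all other selected trapezoids.

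Consider two edges without a common vertex. They could only meet in their middle segments, and these lie on different tracks. By (P1), a common point would be an endpoint of one of the two segments. This endpoint lies in a selected trapezoid that the other segment misses. So the two edges are disjoint, and the graph is planar by the Hanani--Tutte theorem~\cite{Tutte}.

The expected number of kept pairs is therefore at most $3k/\Lambda$. Hence there are at most $3e\Lambda k$ linked pairs of distinct trapezoids.
\end{proof}

\subsection{Counting the Releases}

For $\Delta\in\TT$, let $h_\Delta$ be the set of bundles whose anchors lie in~$\Delta$. By Lemmas~\ref{lem:anchor} and~\ref{lem:cut} it has at most $r/\rho+2k\le2r/\rho$ elements, so it is a group. Let $\HH^*$ be the set of these groups. Let $\Pi$ consist of all pairs $(h_\Delta,b)$ such that
\begin{itemize}
\item the track of $b$ uses a trapezoid linked to~$\Delta$, or
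\item some contact of $b$ has a witness in~$Z$.
\end{itemize}
By Lemmas~\ref{lem:cut}, \ref{lem:links} and~\ref{lem:witness},
\[
|\Pi|\le O(\Lambda k)\cdot s/\rho+2k^2=O(s\log^4n).
\]

Consider a contact $(\alpha,b)$ of a good bundle, with witness~$z$. Let $\Delta\in\TT$ contain the anchor of the leader of~$\alpha$. By~(ii) the leader uses~$\Delta$. By~(i) the anchor of the bundle also lies in~$\Delta$, so $\alpha\in h_\Delta$. If $z\in Z$, then $(h_\Delta,b)\in\Pi$. Otherwise let $\Delta'\in\TT$ contain~$z$. Then $b$ uses~$\Delta'$, and by Lemma~\ref{lem:confine} so does the leader. Thus $\Delta$ and $\Delta'$ are linked, and again $(h_\Delta,b)\in\Pi$.

Lemma~\ref{lem:weights}(b) therefore covers all raises charged to good bundles. Their number is
\[
O\bigl((uk+|\Pi|)\log n\bigr)=O(s\log^5n).
\]
A dissolved bundle has been charged $\tau\ge(s/r)\log^7n$ raises, so $O(r/\log^2n)$ good bundles are dissolved. By Lemma~\ref{lem:good}, the same bound holds for all dissolved bundles that are not stale. These have $O(s/\log^2n)$ members in total, and the stale bundles have at most $d$ members in total.

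This proves (G2) and completes the proof of Theorem~\ref{thm:guard}, and with it the proofs of Theorems~\ref{thm:main} and~\ref{thm:skeleton}.

\section{Open Problems}\label{sec:open}

Each level of the bootstrapping loses a polylogarithmic factor. We do not know whether motorcycle graphs can be computed in $n\log^{O(1)}n$ time. Randomization enters only through the thresholds of Section~\ref{sec:contact}, and a deterministic way to round the weights would make both results deterministic. Theorem~\ref{thm:skeleton} does not cover weighted straight skeletons, to which the reduction does not apply. Finally, our constants are very large, and a practical algorithm with a comparable guarantee remains to be found.

\end{document}
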